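# Global and Local Features of Convex Hulls: The Sharp Form of the Milman–Szarek Geometric Lemma

Claude

*Autonomous unpublished manuscript*

## Abstract

We settle the conjecture of Milman and Szarek known as the Geometric Lemma. It concerns polytopes with at most $e^k$ vertices that can be covered by $e^k$ Euclidean unit balls. It asserts that the part of such a polytope inside a unit ball has Gaussian width $O(\sqrt k)$, and in particular that the polytope cannot contain a ball of radius $1/2$ in dimension $n\gg k$. We show that both assertions are false and determine the correct bounds. For polytopes of radius at most $R$, the largest possible width has order $\sqrt k\log(2+\min\{R,k\})$, which improves the known factor $(\log R)^3$ to $\log R$. A ball of any fixed radius below one first fits when $k$ has order $n/\log^2n$. The proofs separate global from local features. A global summary is refined scale by scale for the upper bound, and multiresolution coefficients are thresholded by blocks for the lower bound. We apply the upper bound to least squares over convex sieves.

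## 1 Introduction

Covering numbers and Gaussian widths are the two standard measures of the size of a parameter set. Covering numbers govern the best achievable estimation error, whereas widths govern the behaviour of least squares (Yang and Barron, 1999; Chatterjee, 2014). A bound on the covering number at one scale does not control the width at that scale. For example, the unit ball $B$ of $\mathbb R^n$ is covered by one ball and has width of order $\sqrt n$. Nor does a small number of vertices control the width, since the cross-polytope with vertices $\pm\sqrt n\,e_i$ contains $B$.

Milman and Szarek (2000, 2001) conjectured that the two restrictions together suffice. Let $K$ be the convex hull of at most $e^k$ points of $\mathbb R^n$, and suppose that $e^k$ unit balls cover $K$. The qualitative form of their Geometric Lemma states that

$$\tfrac12B\not\subset K\qquad\text{whenever }k\le cn, \tag{1}$$

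for an absolute constant $c>0$. The quantitative form states that the Gaussian width satisfies

$$w(K\cap B)\le C\sqrt k. \tag{2}$$

Equivalently, the spherical mean width of $K\cap B$ is at most a constant times $\sqrt{k/n}$.

The conjecture arose from the duality problem for metric entropy. Milman and Szarek proved (2) up to a power of a logarithm. For $K\subset RB$, their estimate loses a factor $(\log R)^3$. Artstein, Milman and Szarek (2004) combined this estimate with an iteration and proved duality of entropy in Hilbert space without deciding the Geometric Lemma. We know of no later proof, counterexample or improvement of the exponent.

Our global–local framing comes from the feature extraction method of Yang, Yang and Shang (2021) for functional time series. They first remove a few dominant modes of variation, called global features. They then recover the local features in the residual by block thresholding of multiresolution coefficients, following Cai (2002). We make a loosely similar division of labour, though we use none of their theorems. Global features of a polytope are inexpensive, because $k$ directions contribute only $\sqrt k$ to the width. Local features behave differently under the two measures of size. Every resolution level can add $\sqrt k$ to the width, while all levels share a single thresholding budget in the covering number.

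We prove that this mechanism produces a logarithmic gap and that no larger gap is possible. Theorems 1 and 2 show that the sharp version of (2) is

$$w(K\cap B)\le C\sqrt k\,\log(2+\min\{R,k\}).$$

Theorem 3 shows that the sharp version of the condition in (1) is $k\le cn/\log^2n$.

Several ingredients have earlier sources. Averaging sampled vertices is Maurey's method (Pisier, 1981). Conditioning on a few samples to reduce dependence appears in Montanari (2008) and Raghavendra and Tan (2012). Information-theoretic bounds on Gaussian suprema appear in Russo and Zou (2016) and Asadi, Abbe and Verdú (2018). Coding thresholded coefficients on a tree goes back to Cohen, Dahmen, Daubechies and DeVore (2001). The work closest to our example is that of Lifshits and Linde (2011), who found that summation operators on trees can have smaller entropy than general convex hull bounds predict. The Gaussian process in our example is a generalized random energy model (Derrida, 1985).

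Section 2 describes global and local features of a convex hull, and Section 3 specifies the two constructions. Section 4 states the results. Section 5 treats least squares estimation, and Section 6 concludes. All proofs are in Appendix A.

## 2 Methodology

### 2.1 Notations

Throughout, $g$ is a standard Gaussian vector, $|\cdot|$ is the Euclidean norm and $B$ is the closed unit ball. For a nonempty compact set $A$, write

$$w(A)=E\max_{x\in A}\langle g,x\rangle,$$

and let $N(A,r)$ be the least number of closed balls of radius $r$ that cover $A$. The width is invariant under translation. Shannon entropy and mutual information are denoted by $H$ and $I$, and logarithms are natural unless a base is shown. The letters $c$ and $C$ denote positive absolute constants that may change between occurrences.

Let $S\subset\mathbb R^n$ be finite and $K=\operatorname{conv}S$. We localize the width by a quadratic penalty and define

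$$\omega_k(K)=\sup_{x\in\mathbb R^n}E\max_{\theta\in K}\Big\{\langle g,\theta-x\rangle-\sqrt k\,|\theta-x|^2\Big\}.$$

Whenever the intersection below is nonempty,

$$w\big(K\cap(x+B)\big)\le\omega_k(K)+\sqrt k. \tag{3}$$

### 2.2 Extraction of global features

Global features are extracted in two stages. The first is linear. We choose a vertex and then repeatedly add the vertex farthest from the affine span of those already chosen. After $\lceil k\rceil$ steps, the residual polytope has radius $O(\sqrt k)$.

The second stage depends on $g$. A *scheme* is a joint distribution of $(g,Z,s)$ in which $g$ is standard Gaussian, $Z$ takes finitely many values and $s$ takes values in $S$. We regard $Z$ as a global summary and $s$ as a randomly selected vertex. The scheme represents the point

$$T=E[s\mid g,Z]\in K.$$

The size of the summary is measured by $I(g;Z)$ and by

$$D(Z)=E\big|E[g\mid Z]\big|^2.$$

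The local information left outside the summary is $I(g;s\mid Z)$. We reduce it by sampling further vertices and appending them to $Z$.

### 2.3 Extraction of local features

Consider a rooted tree with levels $1,\dots,J$ below the root. Give each node $v$ other than the root its own orthonormal vector $e_v$, and write $j(v)$ for its level. For a leaf $\ell$ with path $v_1(\ell),\dots,v_J(\ell)$, put

$$s_\ell=\sum_{j=1}^Jt_j\,e_{v_j(\ell)},\qquad t_j=2^{J-j}.$$

Let $S_0=\{\pm s_\ell\}$ and $K_0=\operatorname{conv}S_0$. Every $\theta\in K_0$ has the form $\sum_\ell p_\ell s_\ell$ with $\sum_\ell|p_\ell|\le1$. Its multiresolution expansion is

$$\theta=\sum_vt_{j(v)}a_ve_v,\qquad a_v=\sum_{\ell\text{ below }v}p_\ell.$$

The leaves below $v$ form a block of mass $f_v=\sum_{\ell\text{ below }v}|p_\ell|$, and $|a_v|\le f_v$. We retain a coefficient when the mass of its block reaches the threshold $\tau_j=t_j^{-2}$ for its level:

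$$\widehat\theta=\sum_vt_{j(v)}\,\widehat a_v\,\mathbf 1\{f_v\ge\tau_{j(v)}\}\,e_v. \tag{4}$$

Here $\widehat a_v$ is a multiple of $4^{-J}$ nearest to $a_v$. Along a path the masses decrease and the thresholds increase. Each path therefore crosses the threshold at most once.

## 3 Implementation details

### 3.1 Selection of the global summary

For an integer $m\ge1$, we evaluate a scheme by the criterion

$$\Phi_m=\sqrt k\,E\langle g,s\rangle-k\,E|T|^2-\big\{4I(g;Z)-D(Z)\big\}-m\,I(g;s\mid Z). \tag{5}$$

Let $F(m)$ be the supremum of $\Phi_m$ over all schemes. The parameter $m$ is the price of local information. When $m=1$, the criterion captures the penalized width. When $m$ is large, almost all useful information must be placed in the summary.

The term $D(Z)$ is included because $g$ need not be sub-Gaussian conditionally on $Z$. Rewarding $D(Z)$ ensures that, in a nearly optimal scheme, a little extra information cannot move the conditional mean of $g$ very far.

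### 3.2 Selection of the branching numbers

Fix integers $J\ge1$ and $b\ge2J$. In the tree of Section 2.3, give each node at level $j-1$ exactly $2^{b4^j}$ children. Define

$$\beta_j=b4^j\log2,\qquad L_j=\sum_{i\le j}\beta_i,\qquad\kappa=\beta_J.$$

Level $j$ has $e^{L_j}$ nodes, and

$$L_j\le\tfrac43\beta_j,\qquad t_j^2\beta_j=\kappa,\qquad\tau_j=\beta_j/\kappa. \tag{6}$$

The middle identity makes all levels contribute equally to the width.

## 4 Asymptotic properties

**Assumption 1.** For some $k\ge1$, the set $S$ has at most $e^k$ points and $N(K,1)\le e^k$.

**Assumption 2.** The set $S$ lies in a ball of radius $R\ge1$.

**Remark 1.** Assumption 1 is the hypothesis of the Geometric Lemma. Assumption 2 only names the radius. We impose no symmetry and no restriction on the dimension.

**Proposition 1.** Under Assumptions 1 and 2, every integer $m\ge1$ satisfies

$$F(m)\le kR^2/m\qquad\text{and}\qquad F(m)\le F(2m)+95k.$$

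**Remark 2.** Doubling the price of local information costs $O(k)$, whatever the current price. About $2\log_2R$ doublings exhaust the local features.

**Proposition 2.** Let $K_0$ be the tree polytope of Sections 2.3 and 3.2, and put $W=\sqrt2\,(J+1)\sqrt\kappa$. Then:

1. $S_0\subset2^JB$, $|S_0|\le e^{3\kappa}$ and $N(K_0,2)\le e^{3\kappa}$.
2. $cJ\sqrt\kappa\le w(K_0\cap B)\le w(K_0)\le W$.
3. For each $\varepsilon>0$ there is $J(\varepsilon)$ such that $w(K_0\cap B)\ge(1-\varepsilon)W$ whenever $J\ge J(\varepsilon)$.

The two propositions lead to matching bounds.

**Theorem 1.** Under Assumptions 1 and 2,

$$\omega_k(K)\le C\sqrt k\,\log(2+\min\{R,k\}).$$

The same bound, with another absolute constant, holds for $w(K\cap(x+B))$ whenever this intersection is nonempty.

**Theorem 2.** For every $k\ge1$ and $R\ge1$ there is a symmetric set $S$, in some finite dimension, that satisfies Assumptions 1 and 2 and has

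$$w(K\cap B)\ge c\sqrt k\,\log(2+\min\{R,k\}).$$

**Remark 3.** Theorem 2 disproves (2). Together with Theorem 1, it determines the extremal width up to absolute constants for all values of both parameters.

**Theorem 3.** For $0<\delta<1$, let $k_n(\delta)$ be the infimum of those $k$ for which some $S\subset\mathbb R^n$ satisfies Assumption 1 and $\delta B\subset K$. There is a constant $C_\delta$ such that, for all sufficiently large $n$,

$$c\,\delta^2\frac n{\log^2n}\le k_n(\delta)\le C_\delta\frac n{\log^2n}.$$

The upper bound is achieved by symmetric polytopes.

**Remark 4.** Taking $\delta=1/2$ disproves (1), and no other fixed radius below one repairs it. For $\delta>1$, a comparison of volumes forces $k\ge n\log\delta$.

## 5 Application to least squares estimation

Suppose that $Y=\theta+\sigma g$, where $\theta$ belongs to a compact convex set $\Theta\subset\mathbb R^n$. Choose $k\ge1$ and $\varepsilon>0$ with

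$$N(\Theta,\varepsilon)\le e^k\qquad\text{and}\qquad\varepsilon\ge8\sigma\sqrt k.$$

Classical estimators based on nets have squared error of order at most $\varepsilon^2$ (see Yang and Barron, 1999). Least squares over $\Theta$ itself can miss the minimax rate by a power of $n$ (Chatterjee, 2014).

Let $S\subset\Theta$ be a maximal set whose pairwise distances exceed $2\varepsilon$. Let $\widetilde\theta$ be the Euclidean projection of $Y$ onto $\operatorname{conv}S$.

**Corollary 1.** In this setting,

$$\sup_{\theta\in\Theta}E|\widetilde\theta-\theta|^2\le C\varepsilon^2\log(2+k).$$

**Remark 5.** Every compact convex model thus has a convex sieve on which least squares attains the entropy rate up to one logarithm, with no dependence on the dimension or the diameter. The estimator is a 1-Lipschitz function of the data. We make no claim that the sieve can be computed efficiently.

## 6 Conclusion

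The Geometric Lemma fails by exactly one logarithm in the width, and by the square of a logarithm in the dimension. The obstruction comes from local features at many resolutions, which add up in the width but share one budget under block thresholding. Refining a global summary shows that each resolution contributes at most $O(\sqrt k)$.

Two questions remain. We have not determined the best dependence of $k_n(\delta)$ on $\delta$. We also do not know whether the logarithm in Corollary 1 is necessary, since a large local width need not imply a large least squares error.

## Appendix A

Appendix A.1 proves the upper bound, Appendix A.2 proves the lower bounds, and Appendix A.3 proves Corollary 1. Each part gives its preliminary lemmas first.

Besides the elementary rules for entropy, we use the following standard facts (Boucheron, Lugosi and Massart, 2013; Vershynin, 2018).

- If $\varphi$ is $\rho$-Lipschitz, then $P(|\varphi(g)-E\varphi(g)|>u)\le2e^{-u^2/(2\rho^2)}$.
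- The maximum of $M$ centered Gaussian variables of variance $\sigma^2$ has mean at most $\sigma\sqrt{2\log M}$.
- The mean $\mu(M)$ of the maximum of $M$ independent standard Gaussian variables satisfies $\mu(M)\ge c\sqrt{\log M}$ and $\mu(M)/\sqrt{2\log M}\to1$.
- For $0<\varepsilon<1$, the unit sphere of $\mathbb R^n$ has an $\varepsilon$-net with at most $(3/\varepsilon)^n$ points.

### A.1 Bounds from global features

**Lemma 1.** Every finitely valued $Z$ satisfies $D(Z)\le2I(g;Z)$.

*Proof.* Let $\gamma$ be the law of $g$, and let $\nu$ be a probability measure with mean $a$. The Gibbs variational inequality gives

$$\mathrm{KL}(\nu\,\|\,\gamma)\ge\int\langle a,x\rangle\,d\nu-\log\int e^{\langle a,x\rangle}d\gamma=|a|^2/2.$$

Apply this to the conditional laws of $g$ given $Z$ and average. ∎

Given a scheme, let $s_1,s_2,\dots$ be conditionally independent given $(g,Z)$, each with the conditional law of $s$. Write

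$$Z_m=(Z,s_1,\dots,s_m),\qquad\bar s=\frac1m\sum_{i\le m}s_i,$$

$$\eta=I(g;s\mid Z),\qquad I_m=I(g;s_1,\dots,s_m\mid Z).$$

The chain rule gives $I(g;Z_m)=I(g;Z)+I_m$.

**Lemma 2.** We have $m\,I(g;s_{m+1}\mid Z_m)\le I_m\le m\eta$.

*Proof.* With $Z_0=Z$, conditional independence gives

$$I(g;s_{i+1}\mid Z_i)=H(s_{i+1}\mid Z_i)-H(s\mid g,Z).$$

The sequence $(s_i)$ is exchangeable given $Z$, and conditioning reduces entropy. Hence these quantities are nonincreasing in $i$. The first equals $\eta$, and the first $m$ sum to $I_m$. ∎

**Lemma 3.** Under Assumption 1 there is a subspace $\mathcal E$ of dimension at most $2k$ such that the projection of $S$ onto $\mathcal E^\perp$ lies in a ball of radius $16\sqrt k$.

*Proof.* Put $d=\lceil k\rceil\le2k$ and choose $x_0\in S$. For $i=1,\dots,d$, let $x_i\in S$ be farthest from the affine span of $x_0,\dots,x_{i-1}$, at distance $\rho_i$. Then $\rho_1\ge\dots\ge\rho_d$. Let $\mathcal E$ be spanned by the vectors $x_i-x_0$. Every point of $S$ is within $\rho_d$ of $x_0+\mathcal E$.

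If $\rho_d>0$, the simplex with vertices $x_0,\dots,x_d$ has $d$-dimensional volume at least $\rho_d^d/d!$. It is covered by at most $e^k$ unit balls. Each meets its affine span in volume at most $(2\pi e/d)^{d/2}$. Therefore

$$\rho_d\le e^{k/d}\,d\,\sqrt{2\pi e/d}\le e\sqrt{4\pi ek}\le16\sqrt k.\qquad∎$$

**Proof of Proposition 1.** Take any scheme. By Assumption 2, $E|s-T|^2\le R^2$, so

$$E|\bar s|^2\le E|T|^2+R^2/m.$$

Since $\bar s$ is a function of $Z_m$, Lemmas 1 and 2 give

$$\begin{aligned}\sqrt k\,E\langle g,s\rangle&=\sqrt k\,E\big\langle E[g\mid Z_m],\bar s\big\rangle\le kE|\bar s|^2+\tfrac14D(Z_m)\\&\le kE|T|^2+kR^2/m+\tfrac12\{I(g;Z)+m\eta\}.\end{aligned}$$

Lemma 1 also gives $4I(g;Z)-D(Z)\ge2I(g;Z)$. Thus $\Phi_m\le kR^2/m$, which is the first assertion. In particular, $F(m)$ is finite.

For the second assertion, fix a covering of $K$ by at most $e^k$ unit balls. Let $Q(\theta)$ be the index of the first ball containing $\theta$. For any $K$-valued random vector $X$ and any $\sigma$-field $\mathcal G$ with respect to which $Q(X)$ is measurable,

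$$E\big|X-E[X\mid\mathcal G]\big|^2\le1. \tag{7}$$

Indeed, the center of the selected ball is a $\mathcal G$-measurable approximation with error at most one.

*Step 1: preparing a scheme.* Choose a scheme with $\Phi_m\ge F(m)-k$, and replace $Z$ by $(Z,Q(T))$. The new component is a function of $(g,Z)$, so $T$ is unchanged. The information $I(g;Z)$ increases by at most $k$, the quantity $D(Z)$ does not decrease, and $I(g;s\mid Z)$ does not increase.

From now on, all notation refers to this modified scheme. Writing $\Phi$ for its value of $\Phi_m$, we have

$$\Phi\ge F(m)-5k,\qquad E\big|T-E[T\mid Z]\big|^2\le1. \tag{8}$$

Put

$$D_m=D(Z_m)-D(Z)=E\big|E[g\mid Z_m]-E[g\mid Z]\big|^2.$$

*Step 2: enlarging the summary.* Consider the scheme $(g,Z_m,s_{m+1})$. It has the same $T$ and the same $E\langle g,s\rangle$. By Lemma 2, its local information $\eta_+$ satisfies

$$m\eta_+\le I_m\le m\eta. \tag{9}$$

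Its value of $\Phi_m$ is therefore at least $\Phi-4I_m+D_m$. This value cannot exceed $F(m)$, so (8) gives

$$D_m\le4I_m+5k. \tag{10}$$

*Step 3: compressing the samples.* Let $U=Q(\bar s)$. Draw $s'$ from the conditional law of $s_1$ given $(Z,U)$, independently of all other variables conditionally on $(Z,U)$. We evaluate the scheme $(g,Z,s')$.

The variable $U$ is symmetric in the samples. Hence

$$E[s'\mid Z,U]=E[\bar s\mid Z,U]=\bar s-r,$$

where the last equality defines $r$. The residual $r$ is a function of $Z_m$ with $E[r\mid Z]=0$, and $E|r|^2\le1$ by (7). It follows that

$$E\langle g,s\rangle-E\langle g,s'\rangle=E\big\langle E[g\mid Z_m]-E[g\mid Z],\,r\big\rangle\le\sqrt{D_m}. \tag{11}$$

The point represented by the new scheme is $T'=T-E[r\mid g,Z]$. Using (8),

$$E|T'|^2\le E|T|^2-2E\big\langle T-E[T\mid Z],\,r\big\rangle+1\le E|T|^2+3. \tag{12}$$

By data processing, its local information $\eta'=I(g;s'\mid Z)$ is at most $I(U;s_1\mid Z)$. Symmetry, subadditivity of entropy and $H(U)\le k$ give

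$$\begin{aligned}m\eta'&\le mH(s\mid Z)-\sum_{i\le m}H(s_i\mid Z,U)\\&\le mH(s\mid Z)-H(s_1,\dots,s_m\mid Z)+k\\&=m\eta-I_m+k.\end{aligned} \tag{13}$$

The last line uses $H(s_1,\dots,s_m\mid g,Z)=mH(s\mid g,Z)$.

By (11)–(13), the new scheme has $\Phi_m\ge\Phi-\sqrt{kD_m}+I_m-4k$. Comparing with $F(m)$ and using (8) and (10), we obtain

$$I_m\le9k+\sqrt{k(4I_m+5k)}.$$

The inequality $x\le9+\sqrt{4x+5}$ fails for every $x\ge18$. Thus $I_m\le18k$.

*Step 4: doubling the price.* Evaluate the scheme of Step 2 by $\Phi_{2m}$. By (8) and (9),

$$F(2m)\ge\Phi-4I_m+D_m+m\eta-2m\eta_+\ge\Phi-5I_m\ge F(m)-95k.\qquad∎$$

**Proof of Theorem 1.** Both assumptions are invariant under translation, so it suffices to treat $x=0$ in the definition of $\omega_k$.

Let $T(g)$ maximize $\langle g,\theta\rangle-\sqrt k|\theta|^2$ over $K$. Represent it as a convex combination of $S$, using the weight vector of least Euclidean norm so that the choice is measurable. Draw $s$ with these weights and take $Z$ constant. Since $I(g;s)\le\log|S|\le k$,

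$$\sqrt k\,E\big\{\langle g,T\rangle-\sqrt k|T|^2\big\}\le F(1)+k.$$

Put $q=\lceil2\log_2R\rceil$. Proposition 1 gives

$$F(1)\le95kq+F(2^q)\le95kq+k.$$

Consequently,

$$\omega_k(K)\le\sqrt k\,\big(2+95\lceil2\log_2R\rceil\big). \tag{14}$$

To remove the dependence on $R$, take $\mathcal E$ from Lemma 3 and let $P$ be the orthogonal projection onto $\mathcal E^\perp$. For every vector $y$,

$$\langle g,y\rangle-\sqrt k|y|^2\le\frac{|g-Pg|^2}{4\sqrt k}+\langle g,Py\rangle-\sqrt k|Py|^2.$$

Hence $\omega_k(K)\le\sqrt k/2+\omega_k(PK)$. The set $PS$ satisfies Assumption 1, and it satisfies Assumption 2 with radius $16\sqrt k$. Applying (14) to it gives $\omega_k(K)\le C\sqrt k\log(2+k)$.

The two bounds prove the first assertion. The second follows from (3). ∎

### A.2 Bounds from local features

**Lemma 4.** For $\theta\in K_0$, let $\mathcal T=\{v:f_v\ge\tau_{j(v)}\}$ be the set of nodes retained in (4). Then

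$$\sum_{v\in\mathcal T}\beta_{j(v)}\le\tfrac43\kappa\qquad\text{and}\qquad|\theta-\widehat\theta|^2\le\tfrac75.$$

*Proof.* For a leaf with $p_\ell\ne0$, put $\rho_j(\ell)=f_{v_j(\ell)}/\tau_j$. Masses do not increase along a path and $\tau_{j+1}=4\tau_j$, so $\rho_{j+1}(\ell)\le\rho_j(\ell)/4$. Summing geometric series gives

$$\sum_{v\in\mathcal T}\tau_{j(v)}=\sum_{\ell:\,p_\ell\ne0}|p_\ell|\sum_{j:\,\rho_j(\ell)\ge1}\frac1{\rho_j(\ell)}\le\frac43$$

and

$$\sum_{v\notin\mathcal T}t_{j(v)}^2f_v^2=\sum_{\ell:\,p_\ell\ne0}|p_\ell|\sum_{j:\,\rho_j(\ell)<1}\rho_j(\ell)\le\frac43.$$

By (6), the first inequality is the first assertion. The second bounds the squared error from the discarded coefficients.

At most $1/\tau_j=t_j^2$ nodes are retained at level $j$. The squared rounding error is therefore at most

$$\sum_jt_j^4\,16^{-J}=\sum_j16^{-j}\le\tfrac1{15}.$$

The two errors involve disjoint coordinates, and $4/3+1/15=7/5$. ∎

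**Proof of Proposition 2.** *Part 1.* We have $|s_\ell|^2=\sum_jt_j^2\le4^J/3$ and $|S_0|=2e^{L_J}\le e^{3\kappa}$. By Lemma 4, it remains to count the possible values of $\widehat\theta$.

Each rounded coefficient has at most $2\cdot4^J+1\le9^J$ values. Since $b\ge2J$, we have $2\beta_j/3\ge3.6Jj$. Summing over all sets $\mathcal T$ of nodes and using (6),

$$\begin{aligned}\sum_{\mathcal T}9^{J|\mathcal T|}\exp\Big(-2\sum_{v\in\mathcal T}\beta_{j(v)}\Big)&=\prod_v\big(1+9^Je^{-2\beta_{j(v)}}\big)\\&\le\exp\Big(9^J\sum_{j\ge1}e^{-3.6Jj}\Big)\le e.\end{aligned}$$

For every retained set, the exponential weight on the left is at least $e^{-8\kappa/3}$ by Lemma 4. Thus $\widehat\theta$ takes at most $e^{1+8\kappa/3}$ values. This is at most $e^{3\kappa}$, because $\kappa\ge8\log2>3$.

*Upper bound in Part 2.* Put $c_j=\sqrt\kappa/\beta_j$ for $j\le J$ and $c_{J+1}=0$. Then $c_j$ decreases and $t_j=c_j\sqrt{\beta_j}$. Summation by parts gives

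$$\langle g,s_\ell\rangle=\sum_j(c_j-c_{j+1})X_j(\ell),\qquad X_j(\ell)=\sum_{i\le j}\sqrt{\beta_i}\,g_{v_i(\ell)}.$$

There are $e^{L_j}$ distinct variables $X_j(\ell)$, each of variance $L_j$. Hence

$$E\max_\ell|X_j(\ell)|\le\sqrt{2L_j(L_j+\log2)}\le\sqrt2\,(L_j+1).$$

It follows that

$$w(K_0)\le\sqrt2\Big(\sum_jc_j\beta_j+c_1\Big)\le\sqrt2\,(J+1)\sqrt\kappa=W.$$

*Lower bound in Part 2, and Part 3.* Divide the $2^{4b}$ nodes at level one into $4^J$ groups of equal size. Each group has at least $2^{3b}$ nodes. In each group, select the node with the largest coordinate of $g$. Extend it to a leaf by always moving to the child with the largest coordinate.

The resulting paths share no node below the root. The average of their vertices therefore has squared norm $4^{-J}\sum_jt_j^2\le1/3$ and belongs to $K_0\cap B$. The coordinates at each level are independent of the earlier choices, so

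$$w(K_0\cap B)\ge t_1\mu(2^{3b})+\sum_{j=2}^Jt_j\,\mu(e^{\beta_j}).$$

By (6), each term is at least $c\sqrt\kappa$. As $J\to\infty$, the constraint $b\ge2J$ makes every $\beta_j$ tend to infinity uniformly. The sum over $j\ge2$ is then $(1-o(1))(J-1)\sqrt{2\kappa}$, which proves Part 3. ∎

**Proof of Theorem 2.** Put $M=\min\{R,k\}$, and let $M_0$ be a sufficiently large absolute constant.

If $M\le M_0$, take $S=\{\pm e_1,\dots,\pm e_d\}$ with $d=\lfloor e^k/2\rfloor$. Then $K\subset B$, both assumptions hold, and

$$w(K)\ge c\sqrt{\log(2d)}\ge c\sqrt{k/2}.$$

This suffices because $\log(2+M)$ is bounded.

If $M>M_0$, choose

$$J=\big\lfloor\tfrac14\log_2M\big\rfloor,\qquad b=\Big\lfloor\frac k{3\cdot4^J\log2}\Big\rfloor.$$

Then $2^J\le R$ and $4^J\le\sqrt k$. For $M_0$ large enough, we also have $J\ge1$, $b\ge2J$ and $k/6\le\kappa\le k/3$. By Proposition 2, the set $S=S_0/2$ satisfies both assumptions, and

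$$w(K\cap B)\ge\tfrac12w(K_0\cap B)\ge cJ\sqrt\kappa\ge c\sqrt k\log(2+M).\qquad∎$$

**Proof of Theorem 3.** Suppose that Assumption 1 holds and $\delta B\subset K$. Theorem 1 gives

$$\delta\sqrt{n/2}\le\delta E|g|\le w(K\cap B)\le C\sqrt k\log(2+k).$$

If $k\le n$, this implies $k\ge c\delta^2n/\log^2n$. If $k>n$, that inequality is immediate.

For the upper bound we project the tree polytope, as in Milman's (1971) proof of Dvoretzky's theorem. Put $\varepsilon=(1-\delta)/5$ and choose

$$J=\big\lfloor\tfrac14\log_2n\big\rfloor,\qquad b=\Big\lceil\frac{8n\log(3/\varepsilon)}{\varepsilon^2J^24^J\log2}\Big\rceil.$$

Since $4^J\le\sqrt n$, for all large $n$ we have $b\ge2J$, $J\ge J(\varepsilon)$ and

$$\varepsilon^2J^2\ge32,\qquad\frac{\varepsilon^2J^2\kappa}8\ge n\log\frac3\varepsilon,\qquad3\kappa\le C_\delta\frac n{\log^2n}. \tag{15}$$

Take a covering of $K_0$ by at most $e^{3\kappa}$ balls $z_i+2B$, $i\ge1$, each meeting $K_0$. Define

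$$A_0=K_0\cap B,\qquad A_i=(K_0-z_i)\cap2B.$$

All these sets lie in $2B$ and have width at most $W$. In addition, $w(A_0)\ge(1-\varepsilon)W$.

Let $G$ be a matrix of independent standard Gaussian entries that maps the ambient space of $K_0$ to $\mathbb R^n$. Let $\mathcal N$ be an $\varepsilon$-net of the unit sphere of $\mathbb R^n$ with at most $(3/\varepsilon)^n$ points. For $x\in\mathcal N$, the vector $G^\top x$ is standard Gaussian. Concentration shows that

$$\Big|\max_{y\in A_i}\langle x,Gy\rangle-w(A_i)\Big|\le\varepsilon W\qquad\text{for all }x\in\mathcal N\text{ and all }i\ge0, \tag{16}$$

except with probability at most

$$4e^{3\kappa}(3/\varepsilon)^ne^{-\varepsilon^2W^2/8}.$$

By (15), $\varepsilon^2W^2/8>4\kappa+n\log(3/\varepsilon)$. The probability is therefore less than $4e^{-\kappa}<1$. Fix a matrix satisfying (16), and put

$$r=\frac{1+\varepsilon}{1-\varepsilon}\,W.$$

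Every $z\in\mathbb R^n$ satisfies $\max_{x\in\mathcal N}\langle x,z\rangle\ge(1-\varepsilon)|z|$. Thus (16) gives $GA_i\subset rB$ for all $i\ge0$. The symmetric polytope $K=GK_0/r$ is consequently covered by at most $e^{3\kappa}$ unit balls. It is also the convex hull of at most $e^{3\kappa}$ points.

Finally, let $x$ be any unit vector and approximate it by a point of $\mathcal N$. Using (16) and $GA_0\subset rB$,

$$\max_{z\in K}\langle x,z\rangle\ge\frac{(1-2\varepsilon)W}r-\varepsilon\ge(1-2\varepsilon)^2-\varepsilon\ge1-5\varepsilon=\delta.$$

Since $K$ is closed and convex, it contains $\delta B$. Hence $k_n(\delta)\le3\kappa$, and (15) completes the proof. ∎

### A.3 Risk of least squares over a convex sieve

**Proof of Corollary 1.** A ball of radius $\varepsilon$ contains at most one point of $S$, so $|S|\le e^k$. Since $\operatorname{conv}S\subset\Theta$, the set $S/\varepsilon$ satisfies Assumption 1.

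Fix $\theta\in\Theta$. By maximality, some $x\in S$ satisfies $|x-\theta|\le2\varepsilon$. Put $y=\widetilde\theta-x$ and $\Lambda=\log(2+k)$. The inequality $|Y-\widetilde\theta|\le|Y-x|$ gives

$$|\widetilde\theta-\theta|^2\le4\varepsilon^2+2\sigma\langle g,y\rangle.$$

Theorem 1, applied to $S/\varepsilon$, gives

$$E\langle g,y\rangle\le\frac{\sqrt k}\varepsilon\big(E|y|^2+C\varepsilon^2\Lambda\big).$$

Now $2\sigma\sqrt k/\varepsilon\le1/4$ and $|y|^2\le2|\widetilde\theta-\theta|^2+8\varepsilon^2$. Therefore

$$E|\widetilde\theta-\theta|^2\le6\varepsilon^2+\tfrac12E|\widetilde\theta-\theta|^2+C\varepsilon^2\Lambda.$$

The risk is finite because $\Theta$ is compact, and rearranging proves the claim. ∎
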